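\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{mainA}{Theorem \ref{thm:blowup}}
\newtheorem*{mainB}{Theorem \ref{thm:fano}}
\newtheorem*{mainC}{Theorem \ref{thm:rankone}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\Num}{\mathrm N}
\newcommand{\Nef}{\operatorname{Nef}}
\newcommand{\Psef}{\operatorname{Psef}}
\newcommand{\mult}{\operatorname{mult}}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\GL}{\operatorname{GL}}

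\begin{document}

\title[Nef cycles that are not pseudoeffective]{Nef cycles that are not pseudoeffective on blow-ups and Fano manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A nef divisor is always pseudoeffective. In higher codimension this can fail, but the known examples come from abelian varieties and hyperk\"ahler fourfolds. We prove that every smooth complex projective variety of dimension $n\ge4$ has a blow-up carrying nef classes that are not pseudoeffective in each codimension from $2$ to $n-2$. This confirms a prediction of Debarre, Ein, Lazarsfeld and Voisin. We also find such classes on Fano manifolds, including the square of the Fermat cubic fourfold and complete intersections of Picard number one.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $X$ be a smooth complex projective variety of dimension $n$. Write $\Psef^k(X)$ for the closed cone spanned by its subvarieties of codimension $k$, and $\Nef^k(X)$ for the cone dual to $\Psef^{n-k}(X)$. For divisors and for curves we always have
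\begin{equation}\label{eq:incl}
\Nef^k(X)\subseteq\Psef^k(X).
\end{equation}
In a 1964 letter to Mumford, Grothendieck asked whether \eqref{eq:incl} holds for all $k$, and whether products of nef classes are nef (see \cite[Remark 2.3]{DELV11}). Both statements are true for smooth spherical varieties \cite{Li15}. Debarre, Ein, Lazarsfeld and Voisin \cite{DELV11} showed that both fail on certain abelian varieties, and Ottem \cite{Ot15} showed that they fail on the variety of lines of a very general cubic fourfold. Such failures are a main reason for studying the smaller positive cones of Fulger and Lehmann \cite{FL17}.

These counterexamples have trivial canonical bundle, so one may wonder whether they are exceptional. In the discussion of their Problem 6.12, the authors of \cite{DELV11} suggest the opposite: nef classes that are not pseudoeffective ``should appear for instance on a sufficiently complicated blow-up of any smooth variety of dimension $\geq 4$.'' To our knowledge this was open even for $\PP^4$, and no rationally connected example was known.

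We confirm this prediction, and then show that the same phenomenon occurs on Fano manifolds. The following three theorems are established in Section \ref{sec:main}.

\begin{mainA}
Let $X$ be a smooth projective variety of dimension $n\ge4$. There is a sequence of blow-ups $\widetilde X\to X$ along smooth centers such that $\Nef^k(\widetilde X)\not\subseteq\Psef^k(\widetilde X)$ for every $2\le k\le n-2$.
\end{mainA}

\begin{mainB}
Let $F$ be the Fermat cubic fourfold and let $n\ge8$. The Fano manifold $X=F\times F\times\PP^{n-8}$ has $\Nef^k(X)\not\subseteq\Psef^k(X)$ for every $4\le k\le n-4$.
\end{mainB}

\begin{mainC}
For every even $n\ge10^{11}$ there is a smooth $n$-dimensional complete intersection of quadrics $Y$, which is Fano of Picard number one, with $\Nef^{n/2}(Y)\not\subseteq\Psef^{n/2}(Y)$. If $n\equiv2\pmod4$, then $Y$ carries a nef class of negative self-intersection.
\end{mainC}

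In every case we exhibit two nef classes with negative intersection number, so both of Grothendieck's questions have a negative answer on these varieties.

For the first two theorems we write down two weakly positive forms on a self-product. On the fourth power of a CM elliptic curve they are among the forms studied in \cite{DELV11}. The new point there is that they are invariant under a finite group whose quotient is rational. The third theorem needs a different argument, since there is only one divisor class to work with. We map $Y$ to many quadrics, and show that no subvariety can strongly favor one ruling on many of them at once. We prove this by an integral estimate on one special member of the family. We then raise the dimension with a torus action, and pass to very general translates of the quadrics.

\begin{remark}
The ranges of $n$ and $k$ in Theorem \ref{thm:blowup} are optimal, since \eqref{eq:incl} holds for $k\le1$ and $k\ge n-1$. The blow-up cannot in general be taken to be the blow-up of a finite set. We show in Proposition \ref{prop:points} that \eqref{eq:incl} holds for every $k$ on the blow-up of $\PP^n$ at any finite set of points.
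\end{remark}

\begin{remark}
We have not tried to optimize the bound in Theorem \ref{thm:rankone}. We do not know whether \eqref{eq:incl} can fail on a Fano manifold of dimension between $4$ and $7$.
\end{remark}

Section \ref{sec:prelim} fixes notation and recalls how nef classes behave under pullback. Section \ref{sec:product} treats self-products and gives the two basic examples. Section \ref{sec:quadrics} studies cycles on fiber products of quadrics. Section \ref{sec:main} deduces the theorems and discusses blow-ups at points. Appendix \ref{app:signs} contains a lemma on sign vectors.

\section{Preliminaries on positive cones}\label{sec:prelim}

\subsection{Numerical classes and negative pairs}
We work over $\C$. Varieties are irreducible, and cycles have real coefficients. For a smooth projective variety $X$ of dimension $n$, let $\Num^k(X)$ be the space of codimension $k$ cycles modulo numerical equivalence. A class $\alpha\in\Num^k(X)$ is nef if $\alpha\cdot Z\ge0$ for every $k$-dimensional subvariety $Z$.

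\begin{definition}
A \emph{negative pair in codimension $k$} on $X$ consists of classes $\alpha\in\Nef^k(X)$ and $\beta\in\Nef^{n-k}(X)$ with $\alpha\cdot\beta<0$.
\end{definition}

The closed cone $\Psef^k(X)$ is dual to $\Nef^{n-k}(X)$. Hence \eqref{eq:incl} fails if and only if $X$ has a negative pair in codimension $k$. Neither member of a negative pair is pseudoeffective.

\subsection{Techniques for producing nef classes}
Let $V$ be a projective variety, possibly singular. We call $\alpha\in H^{2k}(V,\R)$ \emph{nonnegative} if $\int_Z\alpha\ge0$ for every $k$-dimensional subvariety $Z\subseteq V$. By the projection formula, pullbacks of nonnegative classes are nonnegative.

Suppose that $V$ is smooth. A real $(k,k)$-form is \emph{weakly positive} if it restricts to a nonnegative multiple of the volume form on every complex $k$-plane in every tangent space. The class of a closed weakly positive form is nonnegative. We call a cohomology class \emph{algebraic} if it lies in the real span of the classes of subvarieties. A nonnegative algebraic class defines a nef numerical class.

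\begin{lemma}\label{lem:pullback}
Let $f\colon X\to V$ be a surjective morphism of smooth projective varieties of dimensions $n$ and $d$. If $V$ has a negative pair in codimension $a$, then $X$ has one in every codimension $k$ with $a\le k\le a+n-d$.
\end{lemma}

\begin{proof}
Let $(\alpha,\beta)$ be the pair on $V$, and let $H$ be very ample on $X$. Both $f_*$ and intersection with $H$ preserve effective classes. So $f^*\alpha\cdot H^{k-a}$ and $f^*\beta\cdot H^{a+n-d-k}$ are nef. Their product is $\alpha\cdot\beta$ times the degree of a general fiber of $f$, and is therefore negative.
\end{proof}

\section{Two nef classes on a self-product}\label{sec:product}

\subsection{The basic construction}
Let $X$ be a smooth projective variety of dimension $2m$, where $m\ge1$. Let $\omega$ be a K\"ahler form on $X$, and let $\omega_1,\omega_2$ be its two pullbacks to $X\times X$. We use the same letters for their classes.

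\begin{proposition}\label{prop:product}
Let $\sigma$ be a closed form of type $(m+1,m-1)$ on $X$, and put
\[
\eta=\sigma\otimes\bar\sigma+\bar\sigma\otimes\sigma\in H^{4m}(X\times X,\R).
\]
For all sufficiently large $C$, the classes
\begin{align*}
\alpha&=C\,\omega_1^m\omega_2^m-\eta,\\
\beta&=C\,(\omega_1^{m+1}\omega_2^{m-1}+\omega_1^{m-1}\omega_2^{m+1})+\eta
\end{align*}
are nonnegative. For every $C$ we have $\alpha\cdot\beta=-2\bigl(\int_X\sigma\wedge\bar\sigma\bigr)^2$.
\end{proposition}

Note that $\int_X\sigma\wedge\bar\sigma$ is real, because $\sigma$ has even degree.

\begin{proof}
Let $T'\oplus T''$ be the tangent space of $X\times X$ at a point, and let $W$ be a complex subspace of dimension $2m$. Choose an orthonormal basis $e_1,\dots,e_{2m}$ of $W$ which diagonalizes $\omega_1|_W$. Write $e_k=e_k'+e_k''$ with $e_k'\in T'$ and $e_k''\in T''$, and put $\lambda_k=|e_k'|^2$. The vectors $e_k'$ are pairwise orthogonal, and hence so are the vectors $e_k''$. Decompose
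\[
\xi=e_1\wedge\dots\wedge e_{2m}=\sum_p\xi_p,\qquad \xi_p\in\textstyle\bigwedge^pT'\otimes\bigwedge^{2m-p}T''.
\]
By orthogonality,
\begin{equation}\label{eq:xi}
\sum_p|\xi_p|^2t^p=\prod_{k=1}^{2m}(\lambda_kt+1-\lambda_k),
\qquad
\omega_1^p\omega_2^{2m-p}\big|_W=p!\,(2m-p)!\,|\xi_p|^2\vol_W.
\end{equation}
The polynomial in \eqref{eq:xi} has nonnegative coefficients and only real roots. Its coefficients are log-concave by Newton's inequalities, so
\begin{equation}\label{eq:newton}
|\xi_{m+1}|\,|\xi_{m-1}|\le|\xi_m|^2.
\end{equation}

For reasons of type, the value of the form $\sigma\otimes\bar\sigma$ on $\xi\wedge\bar\xi$ equals its value on $\xi_{m+1}\wedge\bar\xi_{m-1}$. As $X$ is compact, there is a constant $c$, independent of the point and of $W$, with
\[
\bigl|\eta|_W\bigr|\le c\,|\xi_{m+1}|\,|\xi_{m-1}|\vol_W.
\]
Let $C\ge c$. The form defining $\alpha$ is weakly positive by \eqref{eq:xi} and \eqref{eq:newton}. The form defining $\beta$ is weakly positive by \eqref{eq:xi} and the inequality $|\xi_{m+1}||\xi_{m-1}|\le|\xi_{m+1}|^2+|\xi_{m-1}|^2$.

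It remains to compute the product. We have $\omega_1^{2m+1}=\omega_2^{2m+1}=0$. Also $\eta\cdot\omega_1^p\omega_2^{2m-p}=0$ for every $p$, since neither $\sigma\wedge\omega^p$ nor $\bar\sigma\wedge\omega^p$ has type $(2m,2m)$. Therefore $\alpha\cdot\beta=-\eta^2$. Finally $\sigma\wedge\sigma=0$ by type, so $\eta^2=2(\int_X\sigma\wedge\bar\sigma)^2$.
\end{proof}

\subsection{A rational fourfold}
Let $E$ be the elliptic curve $y^2=x^3-x$. The automorphism $(x,y)\mapsto(-x,iy)$ multiplies the holomorphic $1$-form $dz=dx/y$ by $i$. It generates an action of the group $\mu_4$ of fourth roots of unity. Let $S_0=(E\times E)/\mu_4$ be the quotient by the diagonal action. The next lemma is classical, and we include its short proof.

\begin{lemma}\label{lem:rational}
The surface $S_0$ is rational.
\end{lemma}

\begin{proof}
The functions $a=x_2/x_1$, $b=y_2/y_1$ and $t=x_1^2$ on $E\times E$ are invariant. They satisfy $b^2(t-1)=a(a^2t-1)$, that is,
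\[
t\,(b^2-a^3)=b^2-a.
\]
Since $a^3\ne a$, this forces $b^2\ne a^3$, and so $t\in\C(a,b)$. Moreover $x_1=y_1^2/(t-1)$ and $y_1^4=t(t-1)^2$. Thus $\C(E\times E)=\C(a,b)(y_1)$ has degree at most $4$ over $\C(a,b)$. It has degree exactly $4$ over the invariant field, which must therefore be $\C(a,b)$.
\end{proof}

\begin{proposition}\label{prop:rational}
Let $S\to S_0$ be a projective resolution of singularities. The smooth rational fourfold $S\times S$ has a negative pair in codimension $2$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:product} with $m=1$ and
\[
X=E\times E,\qquad \sigma=dz_1\wedge dz_2,\qquad \omega=i\,dz_1\wedge d\bar z_1+i\,dz_2\wedge d\bar z_2.
\]
We get nonnegative classes $\alpha,\beta\in H^4(E^4,\R)$ with $\alpha\cdot\beta<0$. Let $z_3,z_4$ be the coordinates on the second copy of $X$. The group $G=\mu_4\times\mu_4$ acts on $E^4$ by
\[
(\zeta,\zeta')\cdot(z_1,z_2,z_3,z_4)=(\zeta z_1,\ \zeta'z_2,\ \zeta z_3,\ \zeta'z_4).
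\]
This action preserves $\omega_1$, $\omega_2$ and $\sigma\otimes\bar\sigma=dz_1\wedge dz_2\wedge d\bar z_3\wedge d\bar z_4$. Hence it preserves $\alpha$ and $\beta$.

Grouping $z_1$ with $z_3$ and $z_2$ with $z_4$, we see that $E^4/G\cong S_0\times S_0$. Since $H^*(E^4/G,\R)=H^*(E^4,\R)^G$, the classes $\alpha,\beta$ are the pullbacks of classes $\alpha_0,\beta_0$ on $S_0\times S_0$. Every surface in $S_0\times S_0$ is the image of a surface in $E^4$, so $\alpha_0$ and $\beta_0$ are nonnegative. Their product is $(\alpha\cdot\beta)/16<0$.

Their pullbacks to $S\times S$ are again nonnegative and have the same product. By Lemma \ref{lem:rational} the surface $S$ is rational, so all cohomology classes on $S\times S$ are algebraic. The two pullbacks therefore form a negative pair.
\end{proof}

\subsection{A Fano eightfold}
Let $F\subseteq\PP^5$ be the Fermat cubic $x_0^3+\dots+x_5^3=0$. As for any smooth cubic fourfold, the cohomology outside degree $4$ is spanned by powers of the hyperplane class, and
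\[
H^4(F,\C)=H^{3,1}\oplus H^{2,2}\oplus H^{1,3},\qquad \dim H^{3,1}=1.
\]
We use the following known property of the Fermat cubic: $H^{2,2}(F)$ is spanned over $\C$ by classes of algebraic cycles \cite{Sh79}, \cite{Be14}.

\begin{proposition}\label{prop:fermat}
The variety $F\times F$ has a negative pair in codimension $4$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:product} with $m=2$, with $\omega$ in the hyperplane class, and with $\sigma$ representing a generator of $H^{3,1}(F)$. The number $c=\int_F\sigma\wedge\bar\sigma$ is nonzero by Poincar\'e duality, so $\alpha\cdot\beta<0$. We only need to check that $\eta$ is algebraic.

The orthogonal complement of $\sigma$ and $\bar\sigma$ in $H^*(F,\R)$ consists of algebraic classes. Let $\{a_l\}$ and $\{a_l^\vee\}$ be dual bases of this complement. The K\"unneth decomposition of the diagonal reads
\[
[\Delta_F]=c^{-1}\eta+\sum_l a_l\otimes a_l^\vee.
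\]
Hence $\eta$ is algebraic.
\end{proof}

\section{Analyzing fiber products of quadrics}\label{sec:quadrics}

\subsection{The varieties and their middle classes}
Throughout this section $m\ge1$ and $N=2m+1$.

Recall that a smooth quadric $Q$ of dimension $2m$ contains two families of $m$-planes, which are exchanged by any orthogonal reflection. Let $\Pi,\Pi'$ be members of the two families. Their classes form a basis of $H_{2m}(Q)$, and their sum is $h^m$, where $h$ is the hyperplane class. We have $\Pi^2=\Pi'^2=1$ and $\Pi\cdot\Pi'=0$ if $m$ is even, and these values are exchanged if $m$ is odd. So the class $\eta_Q=(-1)^m([\Pi]-[\Pi'])$ satisfies
\begin{equation}\label{eq:etaQ}
\eta_Q\cdot\Pi=1,\qquad \eta_Q\cdot\Pi'=-1,\qquad \eta_Q\cdot h^m=0,\qquad \eta_Q^2=2(-1)^m.
\end{equation}
It is well defined up to sign, and a reflection sends it to $-\eta_Q$.

\begin{construction}
Let $q=(q_1,\dots,q_s)$ be a tuple of nondegenerate quadratic forms on $\C^N$. Define
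\[
Y(q)=\{[x:y_1:\dots:y_s]\ :\ y_j^2+q_j(x)=0\text{ for all }j\}\subseteq\PP^{N+s-1}.
\]
The projection $Y(q)\to\PP^{N-1}$ is finite and flat of degree $2^s$. So $Y(q)$ is a complete intersection of dimension $2m$ and degree $2^s$, which may be singular or reducible. For each $j$ there is a finite map of degree $2^{s-1}$ to a smooth quadric,
\[
\varphi_j\colon Y(q)\to Q_j=\{y_j^2+q_j(x)=0\}\subseteq\PP^N.
\]
Put $\eta_j=\varphi_j^*\eta_{Q_j}\in H^{2m}(Y(q),\R)$, and define
\[
\kappa(q)=\sup_Z\ \frac1{\deg Z}\sum_{j=1}^s|\eta_j\cdot Z|,
\]
where $Z$ runs over the $m$-dimensional subvarieties of $Y(q)$.
\end{construction}

By the triangle inequality, $\sum_j|\eta_j\cdot Z|\le\kappa(q)\deg Z$ for every effective $m$-cycle $Z$. The relations \eqref{eq:etaQ} give $\kappa(q)\le s$. The next lemma shows how far we need to improve this.

\begin{lemma}\label{lem:criterion}
Suppose that $Y(q)$ is smooth and $\kappa(q)\le K<\sqrt s$. Then
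\[
\alpha=Kh^m+\sum_j\eta_j,\qquad \beta=Kh^m-(-1)^m\sum_j\eta_j
\]
form a negative pair in codimension $m$. If $m$ is odd, then $\alpha=\beta$.
\end{lemma}

\begin{proof}
Both classes are algebraic, and they are nef by the definition of $\kappa(q)$. By \eqref{eq:etaQ} we have $\eta_j\cdot h^m=0$ and $\eta_j^2=(-1)^m2^s$. For $l\ne j$, the involution $y_j\mapsto-y_j$ fixes $\eta_l$ and negates $\eta_j$, so $\eta_l\cdot\eta_j=0$. Therefore $\alpha\cdot\beta=2^s(K^2-s)<0$.
\end{proof}

\subsection{An integral formula}
We represent $\eta_Q$ by an explicit differential form. This is a version of the classical description of $\eta_Q$ as a vanishing cycle. Let
\[
Q=\{z_1^2+\dots+z_{N+1}^2=0\}\subseteq\PP^N,
\]
and write $\widehat W$ for the affine cone over a projective variety $W$. Define
\[
r\colon\widehat Q\to\R^{N+1},\qquad r(z)=\sqrt2\,\re z.
\]
The real part of the equation of $Q$ says that $z$ has real and imaginary parts of equal length. So $|r(z)|=|z|$ on $\widehat Q$. On $\R^{N+1}$ consider the form
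\[
\gamma=2\pi\,t_{N+1}^2\,e^{-\pi|t|^2}\,dt_1\wedge\dots\wedge dt_{N+1},
\]
whose integral is $1$. The factor $t_{N+1}^2$ will compensate for the ramification of $Q\to\PP^{N-1}$.

\begin{lemma}\label{lem:integral}
For every $m$-dimensional subvariety $W\subseteq Q$ we have $|\eta_Q\cdot W|=\bigl|\int_{\widehat W}r^*\gamma\bigr|$.
\end{lemma}

\begin{proof}
The total space of $\OO_Q(-1)$ maps to $\widehat Q$. The pullback of $\gamma$ to this total space is smooth and closed. Its coefficients and all their derivatives decay rapidly along the fibers. Integrating along the fibers gives a smooth closed $2m$-form $\psi$ on $Q$ such that
\[
\int_W\psi=\int_{\widehat W}r^*\gamma
\]
for every $W$.

If $\Pi\subseteq Q$ is an $m$-plane, then $r$ is a real linear isometry from $\widehat\Pi\cong\C^{m+1}$ onto $\R^{2m+2}$. Thus $\int_\Pi\psi=\pm1$. Changing the sign of the first coordinate commutes with $r$, negates $\gamma$, and takes $\Pi$ to a plane $\Pi'$ of the other family. So $\int_{\Pi'}\psi=-\int_\Pi\psi$. Comparing with \eqref{eq:etaQ} gives $[\psi]=\pm\eta_Q$.
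\end{proof}

\subsection{Diagonal forms with coefficients $\pm1$}
Let $\mathcal A_N$ be the set of real $N\times N$ matrices with zero diagonal in which the absolute values of the entries sum to at most $1$ in every row and in every column. For sign vectors $v_1,\dots,v_s\in\{\pm1\}^N$, put
\[
M(v_1,\dots,v_s)=\max_{A\in\mathcal A_N}\ \sum_{j=1}^s\exp\Bigl(-\frac{N+v_j^{\mathsf T}Av_j}{16}\Bigr).
\]

\begin{proposition}\label{prop:estimate}
Let $q_j(x)=\sum_{a=1}^Nv_{ja}x_a^2$. Then $\kappa(q)\le4\sqrt{m+1}\;M(v_1,\dots,v_s)$.
\end{proposition}

We first isolate the linear algebra. Give $\C^N$ its standard metric.

\begin{lemma}\label{lem:gram}
Let $T\subseteq\C^N$ be a complex subspace of dimension $m+1$. There is a matrix $A\in\mathcal A_N$, depending only on $T$, with the following property. Let $u\in\{1,i\}^N$, put $v_a=u_a^2$, and consider the real linear forms $t_a=\sqrt2\,\re(u_ax_a)$ on $T$. Then
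\[
|dt_1\wedge\dots\wedge dt_N|\le\sqrt e\,\exp\Bigl(-\frac{N+v^{\mathsf T}Av}{16}\Bigr).
\]
\end{lemma}

\begin{proof}
Let $P$ be the matrix of the orthogonal projection onto $T$. Then $R=2P-I$ is Hermitian and unitary, with trace $2(m+1)-N=1$. Put $A_{aa}=0$, and $A_{ab}=\re\bigl((R_{ab})^2\bigr)$ for $a\ne b$. The rows and columns of $R$ are unit vectors, so $A\in\mathcal A_N$.

The inner product of $dt_a$ and $dt_b$ on $T$ is $2\re(u_a\bar u_bP_{ab})$. Hence
\[
|dt_1\wedge\dots\wedge dt_N|^2=\det(I+B),\qquad B_{ab}=\re(u_a\bar u_bR_{ab}).
\]
The matrix $B$ is the real part of a Hermitian unitary matrix. So it is symmetric with eigenvalues in $[-1,1]$, and its trace is $1$. Since $1+\lambda\le e^{\lambda-\lambda^2/4}$ for $\lambda\in[-1,1]$, we get
\[
\det(I+B)\le\exp\Bigl(1-\frac14\sum_{a,b}B_{ab}^2\Bigr).
\]
Now use the identity $2(\re w)^2=|w|^2+\re(w^2)$. As the entries $R_{aa}$ are real,
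\[
2\sum_{a,b}B_{ab}^2=N+\sum_{a,b}v_av_b\re\bigl((R_{ab})^2\bigr)\ge N+v^{\mathsf T}Av.
\]
Substituting and taking square roots proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:estimate}]
Choose $u_{ja}\in\{1,i\}$ with $u_{ja}^2=v_{ja}$. The coordinates $(u_{j1}x_1,\dots,u_{jN}x_N,y_j)$ identify $Q_j$ with $Q$. Let $Z\subseteq Y(q)$ be a subvariety of dimension $m$, and define
\[
r_j\colon\widehat Z\to\R^{N+1},\qquad r_j(x,y)=\sqrt2\,\re(u_{j1}x_1,\dots,u_{jN}x_N,y_j).
\]
Apply Lemma \ref{lem:integral} to $\varphi_j(Z)$ and multiply by the degree of $Z\to\varphi_j(Z)$. This gives
\begin{equation}\label{eq:int}
|\eta_j\cdot Z|=\Bigl|\int_{\widehat Z}r_j^*\gamma\Bigr|.
\end{equation}

The map $x\colon\widehat Z\to\C^N$ is finite. So it is an immersion on a dense Zariski open subset $U$ of the smooth locus, and we may integrate over $U$. Give $U$ the metric pulled back from $\C^N$, with volume form $\vol$. This metric does not depend on $j$.

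Fix a point of $U$. Identify its tangent space with an $(m+1)$-dimensional subspace $T\subseteq\C^N$, and let $A$ be the matrix given by Lemma \ref{lem:gram}. Differentiating the equation of $Q_j$ gives $y_j\,dy_j=-\sum_av_{ja}x_a\,dx_a$. Hence
\[
|y_j|\,|d\re y_j|\le|x|.
\]
The last coordinate of $r_j$ is $t_{N+1}=\sqrt2\,\re y_j$, so it follows that
\[
t_{N+1}^2\,|dt_{N+1}|\le2\sqrt2\,|y_j|\,|x|.
\]
We also have $|r_j|^2=|x|^2+|y_j|^2$ and $|y_j|e^{-\pi|y_j|^2}\le(2\pi e)^{-1/2}$. Together with Lemma \ref{lem:gram}, these give
\begin{align*}
|r_j^*\gamma|
&\le4\sqrt2\,\pi\,|y_j|e^{-\pi|y_j|^2}\;|x|e^{-\pi|x|^2}\;|dt_1\wedge\dots\wedge dt_N|\,\vol\\
&\le4\sqrt\pi\;|x|e^{-\pi|x|^2}\exp\Bigl(-\frac{N+v_j^{\mathsf T}Av_j}{16}\Bigr)\vol.
\end{align*}
The matrix $A$ is the same for all $j$. Summing over $j$ at each point and using \eqref{eq:int}, we find
\begin{equation}\label{eq:sum}
\sum_j|\eta_j\cdot Z|\le4\sqrt\pi\;M(v_1,\dots,v_s)\int_U|x|e^{-\pi|x|^2}\vol.
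\end{equation}

The pushforward of $Z$ to $\PP^{N-1}$ has degree $\deg Z$. By Wirtinger's theorem, the volume of $U\cap\{|x|\le\rho\}$ is $\deg Z$ times the volume of the ball of radius $\rho$ in $\C^{m+1}$. With the Cauchy--Schwarz inequality this gives
\[
\int_U|x|e^{-\pi|x|^2}\vol
=\deg Z\int_{\C^{m+1}}|x|e^{-\pi|x|^2}
\le\deg Z\,\Bigl(\int_{\C^{m+1}}|x|^2e^{-\pi|x|^2}\Bigr)^{1/2}
=\deg Z\,\sqrt{\frac{m+1}{\pi}}.
\]
Substituting into \eqref{eq:sum} completes the proof.
\end{proof}

\subsection{Raising the dimension}
The bound in Proposition \ref{prop:estimate} will be applied with $s$ much larger than $N$, whereas a smooth $Y(q)$ is Fano only when $s<N$. We therefore need to increase $N$ while keeping $s$ fixed. To do so we degenerate cycles to invariant cycles, as in \cite{Hi84}.

\begin{lemma}\label{lem:suspend}
Define forms on $\C^{N+2}$ by $q_j^+(x,w,w')=q_j(x)+ww'$. Then $\kappa(q^+)\le\kappa(q)$.
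\end{lemma}

\begin{proof}
Write $Q_j^+$, $\varphi_j^+$ and $\eta_j^+$ for the objects attached to $q^+$. The group $\C^*$ acts on $Y(q^+)$ by $(w,w')\mapsto(tw,t^{-1}w')$, fixing $x$ and $y$. Letting $t\to0$ shows that every effective cycle is homologous to an effective cycle with invariant components. So it suffices to prove
\[
\sum_j|\eta_j^+\cdot Z|\le\kappa(q)\deg Z
\]
for an invariant subvariety $Z$ of dimension $m+1$. Let $\tau$ be the involution exchanging $w$ and $w'$. It acts on each $Q_j^+$ as a reflection, so $\tau^*\eta_j^+=-\eta_j^+$.

Suppose first that neither $w$ nor $w'$ vanishes identically on $Z$, or that both do. Then $\tau$ sends a general point of $Z$ into its own $\C^*$-orbit. Hence $\tau(Z)=Z$, and $\eta_j^+\cdot Z=0$ for all $j$.

Otherwise we may assume by symmetry that $w'$ vanishes on $Z$ and $w$ does not. The section $Y(q^+)\cap\{w'=0\}$ is the cone over $Y(q)$, and its one-dimensional orbit closures are the lines through the vertex. So $Z$ is the cone over an $m$-dimensional subvariety $W\subseteq Y(q)$, and $\deg Z=\deg W$. The cycle $\varphi^+_{j*}[Z]$ is the cone over $\varphi_{j*}[W]$. Taking cones preserves rational equivalence. It sends $m$-planes of opposite families in $Q_j$ to $(m+1)$-planes of opposite families in $Q_j^+$, because a reflection of $Q_j$ extends to a reflection of $Q_j^+$. By \eqref{eq:etaQ}, we get $|\eta_j^+\cdot Z|=|\eta_j\cdot W|$ for all $j$. The required inequality follows from the one for $W$.
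\end{proof}

\subsection{Very general translates}
It remains to pass from a special member of the family to a smooth one. We use Kleiman's transversality theorem and the usual specialization argument for effective cycles (compare \cite{Ot15}, \cite{CLO16}). Let $q_0=x_1^2+\dots+x_N^2$. For $g=(g_1,\dots,g_s)\in\GL_N(\C)^s$, put $q^g=(q_0\circ g_1,\dots,q_0\circ g_s)$. Every tuple of nondegenerate forms arises in this way.

\begin{lemma}\label{lem:general}
For very general $g$, the variety $Y(q^g)$ is smooth, and $\kappa(q^g)\le\kappa(q)$ for every tuple $q$ of $s$ nondegenerate forms on $\C^N$.
\end{lemma}

\begin{proof}
Kleiman's theorem \cite{Kl74} says that general translates of smooth subvarieties of a complex homogeneous space meet transversally. We apply it to the quadrics $\{q_0(g_jx)=0\}\subseteq\PP^{N-1}$. At a point of $Y(q^g)$, the equations with $y_j=0$ then have independent differentials, which involve only the $dx_a$. Each of the remaining equations is the only one whose differential involves the corresponding $dy_j$. So $Y(q^g)$ is smooth. It is connected, being a complete intersection of positive dimension.

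Let $\mathcal Y\to\GL_N(\C)^s$ be the family of all the $Y(q^g)$. The maps $[x:y]\mapsto[g_jx:y_j]$ define morphisms $\mathcal Y\to Q$. So $h$ and the $\eta_j$ are restrictions of cohomology classes on $\mathcal Y$. The relative Hilbert scheme of the family has countably many irreducible components, each projective over the base. Take $g$ outside the images of the components that do not surject onto the base.

Let $Z\subseteq Y(q^g)$ be an $m$-dimensional subvariety. A component of the Hilbert scheme through $Z$ surjects onto the base, so it also contains a subscheme of $Y(q)$. The $m$-cycle $Z_0$ of that subscheme is effective and is homologous to $Z$ in $\mathcal Y$. Therefore
\[
\sum_j|\eta_j\cdot Z|=\sum_j|\eta_j\cdot Z_0|\le\kappa(q)\deg Z_0=\kappa(q)\deg Z.\qedhere
\]
\end{proof}

\section{Nef and pseudoeffective cones of blow-ups and Fano manifolds}\label{sec:main}

\begin{theorem}\label{thm:blowup}
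Let $X$ be a smooth projective variety of dimension $n\ge4$. There is a sequence of blow-ups $\widetilde X\to X$ along smooth centers such that $\widetilde X$ has a negative pair in every codimension $2\le k\le n-2$. In particular, $\Nef^k(\widetilde X)\not\subseteq\Psef^k(\widetilde X)$ for all these $k$.
\end{theorem}

\begin{proof}
Four algebraically independent rational functions on $X$ give a dominant rational map $X\dashrightarrow\PP^4$. The fourfold $S\times S$ of Proposition \ref{prop:rational} is rational, so there is also a dominant rational map $X\dashrightarrow S\times S$. By Hironaka's theorem \cite{Hi64}, a sequence of blow-ups along smooth centers turns it into a morphism $\widetilde X\to S\times S$, which is surjective. Now apply Proposition \ref{prop:rational} and Lemma \ref{lem:pullback} with $d=4$ and $a=2$.
\end{proof}

By Lemma \ref{lem:pullback}, the conclusion also holds on every further smooth blow-up of $\widetilde X$.

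\begin{theorem}\label{thm:fano}
Let $F$ be the Fermat cubic fourfold and let $n\ge8$. The Fano manifold $F\times F\times\PP^{n-8}$ has a negative pair in every codimension $4\le k\le n-4$.
\end{theorem}

\begin{proof}
A product of Fano manifolds is Fano. Apply Proposition \ref{prop:fermat} and Lemma \ref{lem:pullback} to the projection onto $F\times F$, with $d=8$ and $a=4$.
\end{proof}

\begin{theorem}\label{thm:rankone}
Let $s=10^{11}$ and let $n=2m\ge s$. For very general quadratic forms $q_1,\dots,q_s$ in $n+1$ variables,
\[
Y=\{y_1^2+q_1(x)=\dots=y_s^2+q_s(x)=0\}\subseteq\PP^{n+s}
\]
is an $n$-dimensional Fano manifold of Picard number one with a negative pair in codimension $m$. If $m$ is odd, then $Y$ has a nef class $\alpha$ of codimension $m$ with $\alpha^2<0$.
\end{theorem}

\begin{proof}
We begin with forms in $501$ variables. We have $s<e^{26}<e^{501/18}$. By Lemma \ref{lem:signs}, there are $v_1,\dots,v_s\in\{\pm1\}^{501}$ with
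\[
M(v_1,\dots,v_s)\le501\log(1002)+3<3465.
\]
By Proposition \ref{prop:estimate}, the corresponding tuple of diagonal forms has
\[
\kappa\le4\sqrt{251}\cdot3465<K,\qquad\text{where }K=220000.
\]
Applying Lemma \ref{lem:suspend} a total of $m-250$ times, we get a tuple of $s$ nondegenerate forms in $n+1$ variables with $\kappa<K$. By Lemma \ref{lem:general}, a very general tuple $q$ also has $\kappa(q)<K$, and $Y=Y(q)$ is smooth. Since $K^2=4.84\cdot10^{10}<s$, Lemma \ref{lem:criterion} gives a negative pair $(\alpha,\beta)$ on $Y$, with $\alpha=\beta$ when $m$ is odd.

By adjunction, $-K_Y=(n+1-s)h$ is ample. By the Lefschetz hyperplane theorem, $Y$ has Picard number one.
\end{proof}

We end by showing that blowing up distinct points of $\PP^n$ never produces a negative pair. The proof iterates a standard count of sections with prescribed multiplicities. Bini and Ugaglia \cite{BU26} use linear systems on a subvariety of one higher dimension in a similar way, to show that certain classes on point blow-ups are not nef.

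\begin{proposition}\label{prop:points}
Let $X$ be the blow-up of $\PP^n$ at distinct points $p_1,\dots,p_r$. Then $\Nef^k(X)\subseteq\Psef^k(X)$ for every $k$.
\end{proposition}

\begin{proof}
Fix real numbers $t_i\ge0$ with $\sum_it_i^n=1$. For a nonzero effective $k$-cycle $Z$ on $\PP^n$ put
\[
c(Z)=\frac1{\deg Z}\sum_it_i^k\mult_{p_i}Z.
\]
Let $c_k$ be the supremum of $c(Z)$ over $k$-dimensional subvarieties. It is also the supremum over effective cycles. We claim that $c_k\ge1$ for $1\le k\le n$.

Clearly $c_n=1$. Let $Z$ be a subvariety of dimension $k\ge2$ with $c(Z)>0$. Write $d=\deg Z$ and $m_i=\mult_{p_i}Z$, and choose $\lambda>0$ with $\lambda^kc(Z)<1$. We have $h^0(\OO_Z(\ell))=d\ell^k/k!+O(\ell^{k-1})$. Requiring a section to lie in the $\lceil\lambda t_i\ell\rceil$-th power of the maximal ideal at each $p_i\in Z$ imposes at most
\[
\sum_im_i\frac{(\lambda t_i\ell)^k}{k!}+O(\ell^{k-1})=\lambda^kc(Z)\,\frac{d\ell^k}{k!}+O(\ell^{k-1})
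\]
conditions. So a nonzero such section exists for large $\ell$. Its divisor $D$ has degree $\ell d$, and $\mult_{p_i}D\ge\lambda t_i\ell\,m_i$ by \cite[Theorem 14.9]{Ma86}. Thus $c(D)\ge\lambda c(Z)$. Taking the supremum over $\lambda$ and $Z$ gives $c_{k-1}\ge c_k^{1-1/k}$, and the claim follows by descending induction.

Now let $1\le k\le n-1$. We use the description of the numerical groups of $X$ recalled in \cite{CLO16}. The $k$-cycles have a basis consisting of a general $k$-plane $L$ and a $k$-plane $L_i$ in each exceptional divisor. The strict transform of a $k$-dimensional subvariety $Z\subseteq\PP^n$ has class $(\deg Z)L-\sum_i(\mult_{p_i}Z)L_i$. In these bases the pairing between $k$-cycles and $(n-k)$-cycles is diagonal, with entries $1,-1,\dots,-1$.

Let $\alpha\in\Nef^k(X)$, and put $a=\alpha\cdot L\ge0$ and $b_i=\alpha\cdot L_i\ge0$. Then $\sum_ib_i\mult_{p_i}Z\le a\deg Z$ for every $Z$ of dimension $k$. If $b\neq0$, apply the claim with $t_i^k=b_i/\|b\|_{n/k}$. We obtain $a\ge\|b\|_{n/k}$, which also holds when $b=0$. In the same way, the numbers $a',b_i'$ attached to any $\beta\in\Nef^{n-k}(X)$ satisfy $a'\ge\|b'\|_{n/(n-k)}$. H\"older's inequality gives
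\[
\alpha\cdot\beta=aa'-\sum_ib_ib_i'\ge0.
\]
So $X$ has no negative pair.
\end{proof}

\appendix
\section{Choosing the sign vectors}\label{app:signs}

Here we find the vectors used in the proof of Theorem \ref{thm:rankone}. The argument is a standard application of the probabilistic method. Logarithms are natural.

\begin{lemma}\label{lem:signs}
If $1\le s\le e^{N/18}$, then there are $v_1,\dots,v_s\in\{\pm1\}^N$ with
\[
M(v_1,\dots,v_s)\le N\log(2N)+3.
\]
\end{lemma}

\begin{proof}
Write $f_A(v)=\exp\bigl(-(N+v^{\mathsf T}Av)/16\bigr)$. For $A\in\mathcal A_N$ and $v\in\{\pm1\}^N$ we have $|v^{\mathsf T}Av|\le N$, so $0<f_A(v)\le1$.

We first reduce to finitely many matrices. Let $\mathcal E\subseteq\mathcal A_N$ be the set of matrices with all entries in $\{0,\pm1\}$. Such a matrix has at most one nonzero entry in each row and column, so $|\mathcal E|\le(2N)^N$. By the substochastic form of Birkhoff's theorem, a nonnegative matrix whose row and column sums are at most $1$ is a convex combination of partial permutation matrices. Apply this to the matrix $(|A_{ab}|)$, and then restore the signs of the entries. We see that $\mathcal A_N$ is the convex hull of $\mathcal E$. The function $A\mapsto\sum_jf_A(v_j)$ is convex, so its maximum on $\mathcal A_N$ is attained on $\mathcal E$.

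Next, fix $A\in\mathcal E$ and let $v$ be uniformly distributed in $\{\pm1\}^N$. Draw an arrow $a\to b$ whenever $A_{ab}\ne0$. The resulting graph has at most $N$ arrows. It is a disjoint union of directed paths and directed cycles of length at least $2$. With $\lambda=1/16$ we have
\[
e^{-\lambda v^{\mathsf T}Av}=\prod_{a\to b}\bigl(\cosh\lambda-A_{ab}v_av_b\sinh\lambda\bigr).
\]
The factors coming from different components of the graph are independent. Expanding the product, we see that a path with $k$ arrows contributes $\cosh^k\lambda$ to the expectation. A cycle with $k\ge2$ arrows contributes $\cosh^k\lambda\pm\sinh^k\lambda$. In both cases the contribution is at most
\[
(\cosh^2\lambda+\sinh^2\lambda)^{k/2}=(\cosh2\lambda)^{k/2}\le e^{\lambda^2k}.
\]
Therefore
\[
\mathbb E f_A(v)\le e^{-N/16+N/256}\le e^{-N/18}\le1/s.
\]

Now choose $v_1,\dots,v_s$ independently and uniformly. Since $e^t\le1+2t$ on $[0,1]$,
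\[
\mathbb E\exp\Bigl(\sum_jf_A(v_j)\Bigr)\le(1+2/s)^s\le e^2.
\]
By Markov's inequality, the probability that $\sum_jf_A(v_j)$ exceeds $N\log(2N)+3$ is at most $e^{-1}(2N)^{-N}$. The probability that this happens for some $A\in\mathcal E$ is at most $e^{-1}<1$. So some choice of $v_1,\dots,v_s$ has the required property.
\end{proof}

\end{document}
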